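\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cn}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\co}{co}

\begin{document}

\title[Manifold-valued minimizers of linear growth]{Partial regularity \\ for manifold-valued minimizers of linear growth}
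\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider local minimizers of the area-type integral $\int\sqrt{1+|du|^2}$ among maps of bounded variation from a domain in $\R^n$ into a closed Riemannian manifold. Without any assumption on curvature, topology or range, we prove that a minimizer is smooth near each point of approximate continuity. It has no Cantor part, and its singular set has finite $(n-1)$-dimensional measure. If the target is locally symmetric (for instance, a sphere), two-dimensional or non-positively curved, we also exclude jumps: minimizers belong to $W^{1,1}$ and are smooth outside a closed $\cH^{n-1}$-null set. These results are a counterpart, at the exponent $p=1$, of the partial regularity theory for minimizing $p$-harmonic maps.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{A regularity problem at the endpoint of harmonic map theory}

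Let $\Omega\subset\R^n$, $n\ge2$, be open and bounded. Let $(\cn,h)$ be a smooth, compact and connected $m$-dimensional Riemannian manifold without boundary, isometrically embedded in a Euclidean space. We write $d_h$ for its geodesic distance and $\kappa$ for an upper bound of its sectional curvatures.

The model energy of linear growth for maps $u:\Omega\to\cn$ is $\int\sqrt{1+|du|^2}\,dx$, where $|du|$ is the Hilbert--Schmidt norm. Minimizing sequences may concentrate, so the direct method produces only minimizers of the relaxed functional
\begin{equation}\label{eq:A}
\cA(u;U)=\int_U\sqrt{1+|\nabla u|^2}\,dx+|D^cu|(U)+\int_{J_u\cap U}d_h(u^+,u^-)\,d\cH^{n-1}
\end{equation}
on $BV(\Omega;\cn)$. Here $D^cu$ is the Cantor part of the derivative, and $J_u$ is the jump set, with traces $u^\pm$. We denote by $S_u\supset J_u$ the set of points at which $u$ has no approximate limit. A map $u\in BV(\Omega;\cn)$ is a \emph{local minimizer} if $\cA(u;\Omega)\le\cA(v;\Omega)$ for all $v\in BV(\Omega;\cn)$ that agree with $u$ outside a compact subset of $\Omega$.

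Two questions arise. Do the last two terms of \eqref{eq:A} actually occur for a minimizer? How large is the set where it fails to be smooth? Our first result holds for every target.

\begin{thm}\label{thm1}
Let $u\in BV(\Omega;\cn)$ be a local minimizer of $\cA$.
\begin{enumerate}
\item[(a)] $S_u$ is relatively closed and $u\in C^\infty(\Omega\setminus S_u;\cn)$. In particular, $D^cu=0$.
\item[(b)] At $\cH^{n-1}$-almost every point of $J_u$, we have $u^+\notin\Cut(u^-)$ and $\kappa\,d_h(u^+,u^-)^2\ge\pi^2$. In particular,
\[\cH^{n-1}(S_u)\le\frac{\sqrt{\max\{\kappa,0\}}}{\pi}\,\cA(u;\Omega).\]
\end{enumerate}
\end{thm}

For the classical targets we also rule out the long jumps that (b) allows.

\begin{thm}\label{thm2}
Assume that $\cn$ is locally symmetric, or that $m\le2$, or that $\kappa\,(\diam\cn)^2\le\pi^2$. Then every local minimizer of $\cA$ belongs to $W^{1,1}(\Omega;\cn)$ and is smooth outside a relatively closed set of zero $\cH^{n-1}$-measure.
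\end{thm}

This covers round spheres, projective spaces, Grassmannians, compact Lie groups with bi-invariant metrics, all surfaces, and all non-positively curved targets. As a consequence, the generalized Dirichlet problem can be solved in the Sobolev class.

\begin{cor}\label{cor3}
Let $\cn$ be as in Theorem \ref{thm2}, let $\Omega$ be Lipschitz, and let $u_0\in W^{1,1}(B;\cn)$ for some ball $B\Supset\Omega$. Then
\[\int_\Omega\sqrt{1+|du|^2}\,dx+\int_{\partial\Omega}d_h(u,u_0)\,d\cH^{n-1}\]
attains its minimum on $W^{1,1}(\Omega;\cn)$.
\end{cor}

\subsection{The results in relation to earlier work}

For minimizers of $\int|du|^p$ with $p>1$, partial regularity is due to Schoen and Uhlenbeck \cite{SU} when $p=2$, and to Hardt and Lin \cite{HL} and Luckhaus \cite{Lu} in general. For linear growth, constrained problems go back at least to the work of Giaquinta, Modica and Sou\v cek \cite{GMS} on circle-valued maps, where liftings provide a link with scalar functions. Relaxation and existence for other targets were settled in \cite{ACL,BM,GMu,Mu}. To our knowledge, the regularity of the resulting minimizers for curved targets has remained open, even for $\cn=\mathbb S^2$.

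Much more is known without the constraint. Scalar minimizers are smooth, by the gradient estimate of Bombieri, De Giorgi and Miranda \cite{BDM}. For vector-valued maps, regularity on an open set of full measure was proved in \cite{AG}, and for quasiconvex integrands in \cite{GK}. The latter paper points out that its method does not reach integrands depending on $u$. Sobolev regularity for the area-type integrand is due to Bildhauer \cite{Bi} and to Beck and Schmidt \cite{BS}, and it can fail for more degenerate integrands \cite{Gm}. Very recently, Fussangel, Gmeineder and Nguyen \cite{FGN} showed that the singular set of such an unconstrained minimizer is $\cH^{n-1}$-null. Theorem \ref{thm2} reaches this conclusion for curved targets, where the problem is not convex. Theorem \ref{thm1} moreover identifies the singular set with $S_u$.

The closest results for curved targets concern the total variation. Giacomelli, {\L}asica and Moll \cite{GLM} constructed Lipschitz solutions of its gradient flow. Cabezas-Rivas, Moll and Pallard\'o-Juli\`a \cite{CMP} proved Lipschitz regularity for a denoising problem on surfaces with small range. There the estimate relies on a fidelity term, together with either non-positive curvature or an additional Dirichlet term. None of these is available for \eqref{eq:A}.

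\subsection{The geometry behind the hypotheses}

A jump from $u^-$ to $u^+$ is an infinitely thin layer that runs along a minimizing geodesic. The hypotheses of Theorem \ref{thm2} serve one purpose: they turn the absence of conjugate points on this geodesic into a \emph{scalar} Jacobi inequality (Definition \ref{def:tame}). We do not decide whether long jumps can occur for the remaining targets. Nor do we claim that the bound on the size of the singular set is optimal. Vortices such as $x/|x|$ have finite energy, and they suggest that the optimal dimension is $n-2$.

\subsection{Strategy of the proof}

We first build convex tubes around a point or a geodesic, and confine the minimizer to them by a De Giorgi iteration. Inside a tube, we approximate the given minimizer by classical solutions of
\[\dv\Big[\Big(\frac1W+\sigma\Big)dv\Big]=\text{small forcing},\qquad W=\sqrt{1+|dv|^2}.\]
As in \cite{CMP}, we differentiate this system intrinsically and use the Bochner formula. The difficulty is a curvature term, which can be as large as $W^3$ and has the wrong sign. We compensate for it by adding a divergence built from a solution of a Riccati inequality.

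To reach geodesics of any length below the first conjugate distance, we also need a second Bochner identity, in which derivatives across the layer are suppressed. It reproduces the index form of the geodesic with the exact constant. The outcome is an $L\log L$ bound that is uniform in $\sigma$, and this excludes jumps. Near a point of the target, a Michael--Simon type inequality for the stress-energy tensor improves the bound to a Lipschitz estimate.

\subsection{Structure of the paper}

Section \ref{s:back} collects background results. The tubes are constructed in Section \ref{s:tubes} and the approximation in Section \ref{s:approx}. Sections \ref{s:boch} and \ref{s:lip} contain the a priori estimates. Section \ref{s:jumps} deals with the cut locus and completes the proofs.

\section{Notation and background material}\label{s:back}

Throughout, $\chi=n/(n-1)$. The letters $c,C$ denote positive constants that may change from line to line.

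\subsection{Maps of bounded variation}

We follow \cite{AFP}. Recall that $\cH^{n-1}(S_u\setminus J_u)=0$ and that $D^cu$ is concentrated on $\Omega\setminus S_u$. We use the following case of the relaxation theorem in \cite{BM}; see also \cite{Mu}. \emph{On a ball $B$, the functional $\cA(\cdot;B)$ is the $L^1$-lower semicontinuous envelope of its restriction to $W^{1,1}(B;\cn)$.}

\begin{lemma}\label{lem:comp}
Let $\Pi:\cn\to\cn$ and $\Psi:\cn\to\R$ be Lipschitz, and let $\zeta:\cn\to[0,1]$ be continuous. Assume that $\|d\Pi\|\le1-\zeta$ and $|d\Psi|\le\zeta$ almost everywhere, where $\|\cdot\|$ is the operator norm. Then, for $u\in BV(\Omega;\cn)$ and Borel sets $U$,
\[\cA(\Pi\circ u;U)+\tfrac12|D(\Psi\circ u)|(U)\le\cA(u;U)+\tfrac12\int_U\zeta(u)\,dx.\]
\end{lemma}

\begin{proof}
Since $\zeta$ is continuous, the local Lipschitz constants of $\Pi$ and $\Psi$ are bounded by $1-\zeta$ and $\zeta$ at every point. Integrating along a minimizing geodesic gives $d_h(\Pi p,\Pi p')+|\Psi(p)-\Psi(p')|\le d_h(p,p')$, which handles the jump part. The other two parts follow from the chain rule for Lipschitz maps \cite[Theorem 3.101]{AFP} and the inequality
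\[\sqrt{1+t^2}-\sqrt{1+(1-\zeta)^2t^2}\ge\frac{\zeta t^2}{2\sqrt{1+t^2}}\ge\frac\zeta2(t-1).\qedhere\]
\end{proof}

\subsection{Uniformly elliptic problems}

Let $G(t)=\sqrt{1+t}+G_0(t)$, where $G_0$ is smooth, convex and non-decreasing, with $G_0'=\sigma/2>0$ for large $t$. The next lemma is a standard consequence of Uhlenbeck's theorem \cite{Uh}; compare \cite{GMo}.

\begin{lemma}\label{lem:ell}
There is $\eps_0=\eps_0(n)>0$ with the following property. Let $\cT$ be a compact set that is convex in a chart of $\cn$, with $|h-\mathrm{Id}|\le\eps_0$ on $\cT$, and let $V\in C^3$. Suppose that $v\in H^1(B;\cT)$ locally minimizes $\int G(|dv|^2)+V(x,v)$ among maps with values in a neighbourhood of $\cT$. Then $v\in C^3(B)$. If $V=0$, then $v\in C^\infty(B)$.
\end{lemma}

\begin{proof}
Let $v_0$ be the harmonic replacement of $v$ in a ball $B_\rho$, taken in the chart. It has values in $\cT$. Since $|G(t)-\sigma t/2|\le\eps_0\sigma t+C_G$, minimality gives
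\[\int_{B_\rho}|\nabla(v-v_0)|^2\le C\eps_0\int_{B_\rho}|\nabla v|^2+C_{G,V}\,\rho^n.\]
Campanato's iteration yields $\int_{B_\rho}|\nabla v|^2\le C\rho^{n-2+2\alpha}$ locally, for some $\alpha>0$. Now that $v$ is continuous, we can freeze the metric, and the same argument works for every $\alpha<1$.

Next compare $v$ with the minimizer $v_1$ of $\int_{B_\rho}G(|\nabla\cdot|^2)$ for the frozen metric. This integrand is radial and uniformly convex. Hence $v_1$ stays in the convex hull of its boundary values, and $\nabla v_1$ satisfies Uhlenbeck's excess decay. Minimality gives $\int_{B_\rho}|\nabla(v-v_1)|^2\le C\rho^{n-2+3\alpha}$. Taking $\alpha>2/3$, we find that $\nabla v$ is H\"older continuous. Difference quotients and Schauder theory finish the proof.
\end{proof}

\section{Convex tubes and confinement of minimizers}\label{s:tubes}

\subsection{Tame geodesics}

For a unit speed geodesic $\gamma$, let $K(s)$ be the largest sectional curvature of a plane containing $\gamma'(s)$. If $m=1$, put $K=0$.

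\begin{defn}\label{def:tame}
A minimizing geodesic $\gamma:[0,L]\to\cn$ is \emph{tame} if $\gamma(L)\notin\Cut(\gamma(0))$ and there is a smooth function $y>0$ on $[0,L]$ with $y''+Ky<0$. We allow $L=0$, so that each point, with an arbitrary direction, is a tame geodesic.
\end{defn}

Fix a tame geodesic and set $\Sigma=\gamma([0,L])$. Extend $\gamma$ and $y$ slightly beyond $[0,L]$. With $b=y'/y$, there is $\delta>0$ such that
\begin{equation}\label{eq:ricc}
b'+b^2+K\le-3\delta.
\end{equation}
Near $\Sigma$ we use Fermi coordinates $(s,w)\in\R\times\R^{m-1}$ given by a parallel frame. In these coordinates $h=\mathrm{Id}+O(|w|^2)$, all Christoffel symbols are $O(|w|)$, and
\begin{equation}\label{eq:chr}
\textstyle\sum_\alpha w_\alpha\Gamma^\alpha_{ss}=\ip{R(w,\gamma')\gamma'}{w}+O(|w|^3)\le K(s)|w|^2+O(|w|^3).
\end{equation}
Let $\cT_\eps$ be the closed Euclidean $\eps$-neighbourhood of $\Sigma$ in this chart, and let $\co$ denote the convex hull in the chart. Define the $C^3$ function
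\[F=F_0+F_1,\qquad F_0=\frac{|w|^2}{2y(s)^2},\qquad F_1=\dist(s,[0,L])^4,\]
and its sublevel sets $\cU_t=\{F\le t\}$.

\begin{lemma}\label{lem:F}
There are $t_0,c_*>0$ such that $\cU_{t_0}$ is compact and, on $\cU_{t_0}\setminus\Sigma$,
\[c_*F^{3/4}\le|\nabla F|\le1\qquad\text{and}\qquad\nabla^2F>0\ \text{ on }\ker dF.\]
\end{lemma}

\begin{proof}
Near $\Sigma$ we have $|\nabla F|\ge c(|w|+|F_1'|)$, which gives the first claim. For a tangent vector $X=(t,\xi)$ we have $y^2dF_0(X)=w\cdot\xi-bt|w|^2$. The Euclidean Hessian of $F_0$ is given by
\[y^2D^2F_0(X,X)=|\xi-btw|^2-(b'+b^2)t^2|w|^2-2bt\,y^2dF_0(X).\]
By \eqref{eq:chr}, the Christoffel terms contribute at least $-Kt^2|w|^2-C|w|(|\xi|^2+t^2|w|^2)$. Thus \eqref{eq:ricc} yields, for small $|w|$,
\[\nabla^2F_0(X,X)\ge c(|\xi|^2+t^2|w|^2)-2bt\,dF_0(X).\]
Moreover, $\nabla^2F_1(X,X)\ge F_1''t^2-C|F_1'||X|^2$. If $dF(X)=0$, then $dF_0(X)=-F_1't$. Since $|F_1'|\le\dist(s,[0,L])F_1''$, we obtain, close to $\Sigma$,
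\[\nabla^2F(X,X)\ge\tfrac c2(|\xi|^2+t^2|w|^2)+\tfrac12F_1''t^2.\]
This is positive when $F>0$ and $X\neq0$.
\end{proof}

We extend $F$ by the value $t_0$ outside $\cU_{t_0}$.

\subsection{Folding the target onto a tube}

We combine the retraction of Sharafutdinov \cite{Sh} with a folding device that is classical for geodesic balls; see \cite[Lemma 10.2.4]{Jo} and \cite[Section 5]{CMP}.

For $p\in\cU_{t_0}$ and $0<t\le F(p)$, let $P_t(p)$ be the point at which the flow line of $-\nabla F/|\nabla F|^2$ from $p$ reaches $\{F=t\}$. The flow maps level sets to level sets. A vector $X$ tangent to a level set evolves according to
\begin{equation}\label{eq:flow}
\tfrac{d}{d\tau}|X|^2=-2|\nabla F|^{-2}\,\nabla^2F(X,X)\le0.
\end{equation}
Hence the retraction $R_t:\cU_{t_0}\to\cU_t$, $R_t(p)=P_{\min\{t,F(p)\}}(p)$, does not increase the length of curves. By Lemma \ref{lem:F}, a flow line has length at most $Ct^{1/4}$ below level $t$. So $R_t$ converges uniformly, as $t\to0$, to a map $P_0:\cU_{t_0}\to\Sigma$ that does not increase lengths either.

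\begin{lemma}\label{lem:fold}
For each small $k_0>0$ there is $c_0\in(0,1)$ with the following property. For every $k\in[k_0,2k_0]$ there is a Lipschitz retraction $\Pi_k:\cn\to\cU_k$ such that, almost everywhere,
\[\|d\Pi_k\|\le1-\zeta_k(F),\qquad\text{where}\quad\zeta_k(t)=c_0\min\{(t-k)_+,(3k_0-t)_+\}.\]
\end{lemma}

\begin{proof}
Each subarc of $\gamma$ is the only minimizing geodesic between its endpoints. By compactness, there is $t_1<t_0$ such that minimizing geodesics between points of $\cU_{t_1}$ stay in $\cU_{t_0}$. Then $P_0|_{\cU_{t_1}}$ is $1$-Lipschitz for $d_h$. As $\Sigma$ is isometric to an interval, McShane's theorem extends this map to a $1$-Lipschitz map $\bar P:\cn\to\Sigma$.

For $t\ge k$ put $\ell(t)=\big(k^{1/4}-\frac{c_*}8(t-k)\big)_+^4$. If $k_0$ is small, then $3k_0<t_1$ and $\ell$ vanishes near $t_1$. Let $\Pi_k$ be the identity on $\cU_k$, let $\Pi_k(p)=P_{\ell(F(p))}(p)$ on $\cU_{t_1}\setminus\cU_k$, and let $\Pi_k=\bar P$ elsewhere.

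Suppose that $F(p)>k$ and $\ell(F(p))>0$. Then $d\Pi_k$ preserves the splitting into directions tangent and normal to the level sets. The normal direction is scaled by
\[\frac{|\ell'|\,|\nabla F(p)|}{|\nabla F(\Pi_kp)|}\le\frac{(c_*/2)\ell^{3/4}}{c_*\ell^{3/4}}=\frac12.\]
Tangent vectors are shortened, by \eqref{eq:flow}. If $F(p)\le3k_0$, they are shortened by a factor at most $e^{-c(F(p)-k)}$. Indeed, the flow crosses all levels in $[k,F(p)]$, and these are uniformly convex on the compact set $\{k_0\le F\le3k_0\}$.

To cover the region where $\ell=0$, replace $\ell$ by $\max\{\ell,t\}$ and let $t\to0$. The bounds pass to the uniform limit.
\end{proof}

\subsection{From closeness in mean to uniform closeness}

\begin{prop}\label{prop:DG}
Let $u$ be a local minimizer, and suppose that $r^{-n}\int_{B_r(x_0)}d_h(u,\Sigma)\,dx\to0$ as $r\to0$. Then, for each small $k_0>0$, we have $F(u)\le2k_0$ almost everywhere in a neighbourhood of $x_0$.
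\end{prop}

\begin{proof}
All balls are centred at $x_0$ and have radius at most $1$. For $k\in[k_0,2k_0]$, let $E_k=\{F(u)>k\}$ and $\Psi_k=\int_0^F\zeta_k$. Compare $u$ with the map that equals $\Pi_k\circ u$ in $B_t$ and $u$ outside. For almost every $t$, the new jump on $\partial B_t$ costs at most $\diam\cn\cdot\cH^{n-1}(E_k\cap\partial B_t)$. Lemma \ref{lem:comp} gives
\[|D(\Psi_k\circ u)|(B_t)\le|E_k\cap B_t|+C\,\cH^{n-1}(E_k\cap\partial B_t).\]
The function $\Psi_k\circ u$ is bounded and vanishes off $E_k$. On $E_{k'}$, for $k<k'\le2k_0$, it is at least $c(k'-k)^2$. Apply the Sobolev inequality to $(\Psi_k\circ u)1_{B_t}$ and average over $t\in(\rho',\rho)$. This gives
\[(k'-k)^2\,|E_{k'}\cap B_{\rho'}|^{1/\chi}\le\frac{C}{\rho-\rho'}\,|E_k\cap B_\rho|.\]
Take $k_j=(2-2^{-j})k_0$ and $\rho_j=(1+2^{-j})r/2$. The numbers $a_j=r^{-n}|E_{k_j}\cap B_{\rho_j}|$ satisfy $a_{j+1}\le(C8^ja_j)^\chi$, with $C$ independent of $r$. By hypothesis, $a_0\to0$ as $r\to0$. So for small $r$ we get $a_j\to0$, that is, $F(u)\le2k_0$ almost everywhere in $B_{r/2}$.
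\end{proof}

\section{Approximation by a regularized system}\label{s:approx}

\begin{defn}\label{def:reg}
A map $v\in C^3(B_r;\cT_\eps)$ is a \emph{regularized solution} if, for some $\sigma\in(0,1]$,
\begin{equation}\label{eq:sys}
\sum_i\nabla_i(a\,\partial_iv)=f,\qquad a=\frac1W+\sigma,\quad W=\sqrt{1+|dv|^2}.
\end{equation}
Here $\nabla_i$ is the covariant derivative along $v$, and $f=\nabla_pV(x,v)$ for a $C^3$ function $V(x,p)$. We require that $\nabla_p^2V\ge0$ and $|\nabla_pV|+|\partial_x\nabla_pV|\le1$ along $v$. We associate with $v$ the measure $d\nu=aW^2dx$.
\end{defn}

Minimizers need not be unique, so the approximation has to select the given one.

\begin{prop}\label{prop:approx}
Let $u$ and $x_0$ be as in Proposition \ref{prop:DG}, and let $\eps>0$ be small. There are $r>0$ and regularized solutions $v_j:B_r(x_0)\to\cT_\eps$ such that $v_j\to u$ in $L^1$ and $\sup_j\nu_j(B_r(x_0))<\infty$.
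\end{prop}

\begin{proof}
We may assume that $\cT_\eps$ lies in the interior of $\cU_{t_0}$ and satisfies the hypothesis of Lemma \ref{lem:ell}. Choose $k_1$ with $\cU_{2k_1}\subset\cT_\eps$, and then $k_0$ with $\co\cU_{2k_0}\subset\cU_{k_1}$. By Proposition \ref{prop:DG}, $u(B_{2r})\subset\cU_{2k_0}$ for some ball $B_{2r}\Subset\Omega$ centred at $x_0$.

Take a $W^{1,1}$ recovery sequence for $u$ on $B_{2r}$, compose it with $\Pi_{2k_0}$, and mollify it in the chart. We obtain smooth maps $u_j:\overline{B_{2r}}\to\cU_{k_1}$ with $u_j\to u$ in $L^1$ and $\cA(u_j;B_{2r})\to\cA(u;B_{2r})$.

\emph{Step 1. A convex potential.} Fix one of these maps, $g=u_i$. Using the Euclidean norm of the chart, set
\[V_0(x,p)=\tfrac12|p-g(x)|^2+\Lambda\,(F(p)-k_1)_+^l.\]
The first term is geodesically convex on $\cT_\eps$, because the Christoffel symbols are $O(\eps)$. By Lemma \ref{lem:F}, $\nabla^2F+C\,dF\otimes dF>0$ on $\{k_1\le F\le2k_1\}$ for large $C$. So the second term is convex on $\cU_{2k_1}$ if the integer $l\ge4$ is large.

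Next take $\Lambda$ so large that $\ip{\nabla_pV_0}{\nabla F}>0$ on $\cU_{t_0}\cap\{F\ge2k_1\}$. Finally take $\vartheta\in(0,1)$ so small that $V=\vartheta V_0$ satisfies the bounds in Definition \ref{def:reg}.

\emph{Step 2. Minimization.} Choose $\sigma_j\in(0,1]$ with $\sigma_j\int|du_j|^2\to0$. Let $v_j$ minimize
\[\int_{B_r}\sqrt{1+|dv|^2}+\frac{\sigma_j}2|dv|^2+V(x,v)\,dx\]
among the maps in $H^1(B_r;\cU_{t_0})$ with the same trace as $u_j$. Composition with $R_{2k_1}$ does not increase $|dv|$, and it strictly decreases $V$ wherever it moves a point. Hence $v_j$ takes values in $\cU_{2k_1}$. By Lemma \ref{lem:ell}, it is a regularized solution.

Extend $v_j$ by $u_j$ to $B_{2r}$. Comparison with $u_j$ gives
\[\limsup_j\Big(\cA(v_j;B_{2r})+\frac12\int_{B_r}\sigma_j|dv_j|^2+\vartheta|v_j-g|^2\Big)\le\cA(u;B_{2r})+\frac\vartheta2\int_{B_r}|u-g|^2.\]
This bounds $\limsup_j\nu_j(B_r)$ independently of $i$. Any $L^1$ limit point of $(v_j)$ agrees with $u$ outside $B_r$. So lower semicontinuity and minimality give $\liminf_j\cA(v_j;B_{2r})\ge\cA(u;B_{2r})$. Therefore
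\[\limsup_j\|v_j-g\|_{L^2(B_r)}\le\|u-g\|_{L^2(B_r)},\]
however small $\vartheta$ is. Let $i\to\infty$ and take a diagonal sequence.
\end{proof}

\section{Second order estimates near a geodesic}\label{s:boch}

Let $v:B_r\to\cT_\eps$ be a regularized solution. No constant in this section or the next depends on $\sigma$ or $V$.

\subsection{Notation in a singular value frame}

Write $v_i=\partial_iv$, $z_i=v_i/W$, $H_{ik}=\nabla_iv_k=H_{ki}$ and $H_k=(H_{ik})_i$. Then $W_k:=\partial_kW=\sum_i\ip{z_i}{H_{ik}}$. Set
\[A_{ik}=\delta_{ik}-\ip{z_i}{z_k},\qquad E=|H|^2-|\nabla W|^2,\qquad\cD=\frac EW+\sigma|H|^2=aE+\sigma|\nabla W|^2.\]
At a given point, rotate the domain and choose an orthonormal frame $(e_\alpha)$ of $T_v\cn$ such that $z_i=\mu_ie_i$ with $\mu_1\ge\mu_2\ge\dots\ge0$. Components with an index out of range are taken to be zero. Put $\lambda_i=W\mu_i$ and
\[q=1-\mu_1^2=W^{-2}+\sum_{i\ge2}\mu_i^2,\qquad Q=qW^2=1+\sum_{i\ge2}\lambda_i^2,\qquad\cQ=aW^2Q.\]
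Thus $A=\operatorname{diag}(1-\mu_i^2)\ge qI\ge W^{-2}I$, and $\mu_i\le\sqrt q$ for $i\ge2$.

\begin{lemma}\label{lem:alg}
All components $H^\alpha_{ik}$ other than $H^1_{11}$ are $O(\sqrt E)$, and $\sqrt q\,|H^1_{11}|\le C\sqrt E$. Moreover, $W|\nabla z|\le\sqrt E$, and
\begin{equation}\label{eq:Wk}
W_k=H^1_{1k}+O(\sqrt{qE})\quad(k\ge2),\qquad q|\nabla W|^2\le A\nabla W\cdot\nabla W\le CE.
\end{equation}
\end{lemma}

\begin{proof}
We have $W_k=\sum_i\mu_iH^i_{ik}$, so $W_k^2\le\sum_i(H^i_{ik})^2$ and $E\ge\sum_k\sum_{\alpha\ne i}(H^\alpha_{ik})^2$. By the symmetry of $H$, this bounds all components except the $H^k_{kk}$.

Let $t=H^k_{kk}$ and write $W_k=\mu_kt+t'$, so that $|t'|^2\le(1-\mu_k^2)E$. From $E\ge t^2-(\mu_kt+t')^2$ we obtain $\sqrt{1-\mu_k^2}\,|t|\le3\sqrt E$. Since $\mu_k^2\le1/2$ for $k\ge2$, the first assertion follows, and so does \eqref{eq:Wk}. Finally, $W\nabla_kz_i=H_{ik}-z_iW_k$ gives $W^2|\nabla_kz|^2\le|H_k|^2-W_k^2$.
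\end{proof}

\subsection{Two Bochner inequalities}

For a field of symmetric matrices $0\le M\le I$, define the vector field
\[Y^M_i=\sum_{k,l}M_{kl}\ip{\nabla_k(av_i)}{v_l}.\]
We have $\nabla_k(av_i)=aH_{ik}-W^{-1}W_kz_i$. Commuting derivatives and using \eqref{eq:sys}, we find
\begin{equation}\label{eq:boch}
\begin{aligned}
\dv Y^M={}&\sum_{k,l}M_{kl}\Big(a\ip{H_k}{H_l}-\frac{W_kW_l}W\Big)+\sum_{i,k,l}\partial_iM_{kl}\ip{\nabla_k(av_i)}{v_l}\\
&-a\sum_{i,k,l}M_{kl}\ip{R(v_k,v_i)v_i}{v_l}+\sum_{k,l}M_{kl}\ip{\nabla_kf}{v_l}.
\end{aligned}
\end{equation}
By the convexity of $V$, the last sum is at least $-CW$.

Let $\Theta=\sqrt E/W+\sigma|H|$. Then $\Theta^2\le2a\cD$ and $\sqrt E\,\Theta\le\cD$. The quantities
\[N_{kil}=W^{-1}\ip{\nabla_k(av_i)}{v_l}=\ip{\nabla_kz_i+\sigma H_{ik}}{z_l}\]
satisfy $|N_{kil}|\le\mu_l\Theta$. Consequently,
\begin{equation}\label{eq:Ysize}
|Y^M|^2\le CaW^2\cD,\qquad|Y^A|\le C\sqrt q\,W\Theta.
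\end{equation}

The choice $M=I$ gives the usual Bernstein inequality; compare \cite[Section 7.1]{CMP}. Since $\sum_{i\ne k}\lambda_i^2\lambda_k^2\le2W^2Q$ and $W\le\cQ$, it reads
\begin{equation}\label{eq:YI}
Y^I=A\nabla W+\sigma W\nabla W,\qquad\dv Y^I\ge\cD-C_1\cQ,
\end{equation}
for some $C_1\ge1$. The choice $M=A$ gives a sharp constant when $dv$ is almost of rank one and almost parallel to $\gamma$. To state it, put
\[E_1=\sum_{k\ge2}(H^k_{k1})^2\le E,\qquad\omega^2=q+|dw(e_1)|^2.\]

\begin{lemma}\label{lem:YA}
With $K$ evaluated at $s(v)$,
\[\dv Y^A\ge aE_1-C\sqrt q\,\cD-(K+C\omega+C\eps)\cQ-CaW^2.\]
\end{lemma}

\begin{proof}
We estimate the first three sums in \eqref{eq:boch}. The numbers $a|H_k|^2-W_k^2/W$ are non-negative and add up to $\cD$. Also $A_{kk}\ge1-q$ for $k\ge2$. So, by \eqref{eq:Wk}, the first sum is at least
\begin{equation}\label{eq:T1}
\sum_{k\ge2}\Big(a|H_k|^2-\frac{(H^1_{1k})^2}W\Big)-C\sqrt q\,\cD.
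\end{equation}

For the second sum, let $B_{ikl}=W\ip{\nabla_iz_k}{z_l}=\mu_l(H^l_{ik}-\delta_{kl}\mu_kW_i)$. Then
\[W\partial_iA_{kl}=-B_{ikl}-B_{ilk},\qquad N_{kil}=W^{-1}B_{kil}+\sigma\mu_lH^l_{ik}.\]
By Lemma \ref{lem:alg}, $|B_{ikl}|\le\sqrt{qE}$ for $l\ge2$, and $B_{ik1}=\mu_1H^1_{ik}$ for $k\ge2$. In the remaining case,
\[B_{i11}=\mu_1\Big(qH^1_{1i}-\mu_1\sum_{j\ge2}\mu_jH^j_{ji}\Big)=O(\sqrt{qE}).\]
In the sum $\sum W\partial_iA_{kl}N_{kil}$, the terms with $l\ge2$ and those with $k=l=1$ are therefore $O(\sqrt q\,\cD)$. For $l=1$ and $k\ge2$ we have $W\partial_iA_{k1}=-H^1_{ik}+O(\sqrt{qE})$, while
\[N_{ki1}=\mu_1aH^1_{ik}\quad(i\ge2),\qquad N_{k11}=\sigma\mu_1H^1_{1k}+O(\sqrt{qE}/W).\]
So the second sum is at least
\[-\sum_{k\ge2}\Big(a\sum_{i\ge2}(H^1_{ik})^2+\sigma(H^1_{1k})^2\Big)-C\sqrt q\,\cD.\]
When we add \eqref{eq:T1}, all components with upper index $1$ cancel. What remains is at least $aE_1-C\sqrt q\,\cD$.

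The curvature sum equals $-a\sum_{i\ne k}A_{kk}\lambda_i^2\lambda_k^2\sec(e_i,e_k)$. The terms with $i\ge2$ are $O(q\cQ)$. For $i=1$ and $k\ge2$, we have $A_{kk}\lambda_1^2=W^2(1+O(q))$. Since $e_1$ is within $C(|dw(e_1)|+\eps)$ of $\pm\partial_s$, we also have $\sec(e_1,e_k)\le K+C\omega+C\eps$. The claim follows from $\sum_{k\ge2}\lambda_k^2=Q-1$.
\end{proof}

\subsection{Compensating for the curvature}

The function $q$ need not be smooth, so we replace it by
\[\tilde q=\frac12\Big(1-\sum_{i,k}\ip{z_i}{z_k}^2\Big)=\frac12\Big(1-\sum_i\mu_i^4\Big),\qquad\tilde Q=W^2\tilde q.\]
Then $\max\{q/2,\,q-q^2\}\le\tilde q\le q$. Direct differentiation gives
\[\partial_k\tilde Q=\sum_i\Big(1+\sum_j\mu_j^4-2\mu_i^2\Big)\lambda_iH^i_{ik}.\]
The coefficient in brackets lies in $[0,2q^2]$ for $i=1$, and it equals $2+O(q)$ for $i\ge2$. Lemma \ref{lem:alg} thus yields
\begin{equation}\label{eq:dQ}
|\partial_1\tilde Q|\le2\sqrt{QE_1}+Cq\sqrt{QE},\qquad|\nabla\tilde Q|\le C\sqrt{QE},\qquad|\nabla\tilde q|\le\frac{C\sqrt{qE}}W.
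\end{equation}
For a smooth function $\phi$ on $\cT_\eps$, put $X^\phi=a\tilde Q\,\nabla(\phi\circ v)$. By \eqref{eq:sys},
\begin{equation}\label{eq:X}
\dv X^\phi=a\tilde Q\sum_i\nabla^2\phi(v_i,v_i)+a\sum_i\partial_i\tilde Q\,d\phi(v_i)+\tilde Q\,d\phi(f).
\end{equation}

\begin{prop}\label{prop:Z}
If $\eps$ is small, depending only on $n$, $\cn$ and $\gamma$, there is a $C^1$ vector field $Z$ on $B_r$ such that
\[\dv Z\ge c(\cD+\cQ)-CaW^2,\qquad|Z|^2\le CaW^2(\cD+\cQ).\]
\end{prop}

\begin{proof}
We take
\[Z=\tau Y^I+\theta(\tilde q)\,Y^A+X^\phi,\qquad\phi=-\log y(s)+\tfrac\Lambda2|w|^2,\]
and choose $\tau$, $\theta$, $\Lambda\ge1$ and $\eps\le1/\Lambda$, in this order. The bound on $|Z|$ follows from \eqref{eq:Ysize} and $|X^\phi|\le CaWQ$.

\emph{Step 1. The first two terms.} Let $\tau=\delta/(2C_1)$. By \eqref{eq:Ysize} and \eqref{eq:dQ},
\[|\nabla(\theta\circ\tilde q)\cdot Y^A|\le C\tilde q\,|\theta'(\tilde q)|\,\cD.\]
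Take a smooth logarithmic cut-off $\theta:[0,1]\to[0,1]$ that equals $1$ on some interval $[0,q_0]$, with $\sqrt t\,\theta(t)+t|\theta'(t)|$ uniformly small. Then \eqref{eq:YI} and Lemma \ref{lem:YA} give
\begin{equation}\label{eq:Z1}
\dv(\tau Y^I+\theta Y^A)\ge\tfrac{3\tau}4\cD-\tfrac\delta2\cQ+\theta\big[aE_1-(K+C\omega+C\eps)\cQ\big]-CaW^2.
\end{equation}

\emph{Step 2. The third term.} On $\cT_\eps$ we have
\[d\phi=-b\,ds+O(\Lambda\eps),\qquad\nabla^2\phi=-b'ds^2+\Lambda|dw|^2+O(\Lambda\eps).\]
Moreover, $\sum_ids(z_i)^2=1+O(\omega^2+\eps)$. The kernel of $dw$ is a line, and $dw$ is almost isometric on its orthogonal complement. So $\sum_i|dw(z_i)|^2$ is at least $\frac12\sum_{i\ge2}\mu_i^2=\frac12(q-W^{-2})$. It is also at least $\mu_1^2|dw(e_1)|^2\ge|dw(e_1)|^2-2q$. Averaging these two bounds with weights $5/6$ and $1/6$, we get
\[\sum_i|dw(z_i)|^2\ge\frac{\omega^2}{12}-W^{-2}.\]
The first term of \eqref{eq:X} is therefore at least
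\[\Big(-b'+\frac{\Lambda\omega^2}{24}-C\omega^2-C\Lambda\eps\Big)\cQ-\Lambda aW^2.\]
By \eqref{eq:dQ}, and since $|d\phi(v_i)|\le C\sqrt q\,W$ for $i\ge2$, the second term is at least
\[-2a|b|W\sqrt{QE_1}-C(\omega+\Lambda\eps)\,aW\sqrt{QE}.\]
The third is at least $-CW\sqrt Q\ge-\frac\delta2\cQ-CaW^2$. Young's inequality now gives
\begin{equation}\label{eq:Z2}
\dv X^\phi\ge\Big(-b'-\frac\delta2+\frac{\Lambda\omega^2}{24}-C\omega^2-C\Lambda\eps\Big)\cQ-2a|b|W\sqrt{QE_1}-\frac\tau4\cD-C\Lambda aW^2,
\end{equation}
where $C$ does not depend on $\Lambda$ or $\eps$.

\emph{Step 3. Conclusion.} Add \eqref{eq:Z1} and \eqref{eq:Z2}. Where $\tilde q\le q_0$, we have $\theta=1$ and $aE_1-2a|b|W\sqrt{QE_1}\ge-b^2\cQ$. Using \eqref{eq:ricc} and $C\omega\le\delta/2+C'\omega^2$, we obtain
\[\dv Z\ge\frac\tau2\cD+\Big(\frac{3\delta}2+\Big(\frac\Lambda{24}-C\Big)\omega^2-C\Lambda\eps\Big)\cQ-C\Lambda aW^2.\]
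Where $\tilde q>q_0$, we have $\omega^2>q_0$. We drop $\theta aE_1$ and use $2a|b|W\sqrt{QE_1}\le\frac\tau4\cD+C\cQ$ to get
\[\dv Z\ge\frac\tau4\cD+\Big(\frac{\Lambda q_0}{24}-C\Big)\cQ-C\Lambda aW^2.\]
It remains to take $\Lambda$ large and then $\eps$ small.
\end{proof}

The last step uses a logarithmic test function, in the manner of \cite{Bi}.

\begin{cor}\label{cor:LlogL}
For small $\eps$, we have $\int_{B_{r/2}}\log W\,d\nu\le C_r\,\nu(B_r)$.
\end{cor}

\begin{proof}
Let $\eta\in C_c^\infty(B_r)$ equal $1$ on $B_{r/2}$. Testing Proposition \ref{prop:Z} with $\eta^2$ gives $\int\eta^2\cD\le C_r\nu(B_r)$.

The function $\psi=\frac12(s^2+|w|^2)$ satisfies $\nabla^2\psi\ge h/2$ on $\cT_\eps$. Hence $\dv(a\nabla(\psi\circ v))\ge\frac12aW^2-C$. Testing with $\eta^2\log W$ yields
\[\int\eta^2\log W\,d\nu\le C\int\eta^2a|\nabla W|\,dx+C_r\nu(B_r).\]
By \eqref{eq:Wk}, $a|\nabla W|\le CaW\sqrt E\le C(aW^2+\cD)$, which concludes the proof.
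\end{proof}

\section{Lipschitz regularity for small range}\label{s:lip}

\subsection{A Sobolev inequality from the stress-energy tensor}

When $m>1$, the tensor $WA$ is in general not induced by a graph. Nevertheless, the covering argument of Michael and Simon \cite{MS} can be adapted to it. The relative isoperimetric inequality in $\R^n$ takes the place of the lower density bound.

\begin{lemma}\label{lem:sob}
For every regularized solution and every $\varphi\in C^1_c(B_r)$,
\[\Big(\int|\varphi|^{2\chi}d\nu\Big)^{1/\chi}\le C(n)\int WA\nabla\varphi\cdot\nabla\varphi+\sigma W^2|\nabla\varphi|^2+(\cD+aW^2)\varphi^2\,dx.\]
\end{lemma}

\begin{proof}
Let $\mathsf h=|\sum_i\nabla_iz_i|$. We compute
\[\sum_i\partial_i(WA_{ik})=-\Big\langle\sum_i\nabla_iz_i,v_k\Big\rangle,\qquad(1+\sigma W)\sum_i\nabla_iz_i=f-\sigma\sum_iW_iz_i,\]
the second identity being a restatement of \eqref{eq:sys}. Hence
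\begin{equation}\label{eq:h}
|\dv(WA)|\le W\mathsf h,\qquad W\mathsf h^2\le2W+2\sigma|\nabla W|^2\le2(aW^2+\cD).
\end{equation}

Let $U\Subset B_r$ be a smooth open set with unit normal $\mathbf n$. Put $M_0=\int_UW\,dx$, and let $P$ be the measure
\[P=W|A^{1/2}\mathbf n|\,\cH^{n-1}\llcorner\partial U+W\mathsf h\,1_U\,dx.\]
Since $A\ge W^{-2}I$, we have $P\ge\cH^{n-1}\llcorner\partial U$. We claim that
\begin{equation}\label{eq:iso}
M_0^{1/\chi}\le C(n)\,P(\R^n).
\end{equation}

Fix $x\in U$ and let $M(t)=\int_{U\cap B_t(x)}W$. Apply the divergence theorem to the field $WA(\cdot-x)$ on $U\cap B_t(x)$. As $\operatorname{tr}A\ge n-1$ and $A\le I$, we get $(n-1)M\le tM'+tP(B_t(x))$. Equivalently,
\begin{equation}\label{eq:mono}
(t^{1-n}M)'\ge-t^{1-n}P(B_t(x)).
\end{equation}
Define $\rho$ by $\rho^n=C_2M_0$, where $C_2=C_2(n)$ is large. We show that some $t\le\rho$ satisfies
\begin{equation}\label{eq:good}
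M(5t)\le2\cdot5^{n-1}\rho\,P(B_t(x)).
\end{equation}

Suppose not, and let $M_*=\sup_{t>0}t^{1-n}M(t)<\infty$. Then $P(B_t(x))\le M_*t^{n-1}/(2\rho)$ for all $t\le\rho$. Integrating \eqref{eq:mono} up to $\rho$ gives $M_*\le\rho^{1-n}M_0+M_*/2$. It follows that
\[\cH^{n-1}(\partial U\cap B_t(x))\le P(B_t(x))\le t^{n-1}/C_2\qquad(t\le\rho).\]
On the other hand, $|U|\le M_0<|B_\rho|/2$. So $U$ fills exactly half of $B_t(x)$ for some $t<\rho$. For large $C_2$, this contradicts the relative isoperimetric inequality. Thus \eqref{eq:good} holds. Vitali's covering lemma now gives $M_0\le C\rho P(\R^n)$, which is \eqref{eq:iso}.

By density we may assume that $\varphi$ is smooth. Apply \eqref{eq:iso} to the superlevel sets of $\varphi^2$. The coarea formula and Minkowski's inequality give
\[\Big(\int|\varphi|^{2\chi}W\Big)^{1/\chi}\le C\int\big(|\varphi|\,|A^{1/2}\nabla\varphi|+\mathsf h\varphi^2\big)W.\]
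The Euclidean Sobolev inequality, applied to $\sigma W^2\varphi^2$, gives
\[\Big(\int|\varphi|^{2\chi}(\sigma W^2)^\chi\Big)^{1/\chi}\le C\int\sigma W^2|\nabla\varphi|^2+\sigma(W^2+|\nabla W|^2)\varphi^2.\]
We conclude by \eqref{eq:h} and the inequality $aW^2\le2W+(\sigma W^2)^\chi$.
\end{proof}

\subsection{The gradient estimate}

\begin{prop}\label{prop:lip}
Let $L=0$, and let $\eps$ be small. For every regularized solution $v:B_r\to\cT_\eps$, the quantity $\sup_{B_{r/8}}W$ is bounded in terms of $n$, $\cn$, $\gamma$, $r$ and an upper bound for $\nu(B_r)$.
\end{prop}

\begin{proof}
Set $p=5n$.

\emph{Step 1. A reverse H\"older inequality.} Since $L=0$, the function $\psi=\frac12(s^2+|w|^2)$ now also satisfies $|d\psi|\le2\eps$. Take $\phi=4(C_1+2)\psi$ and $Z=Y^I+X^\phi$. By \eqref{eq:YI}, \eqref{eq:dQ} and \eqref{eq:X},
\[\dv Z\ge\cD+2\cQ-C\eps(\cD+\cQ)-CaW^2.\]
Furthermore, $\nabla W\cdot Y^I\ge0$, and by \eqref{eq:Wk},
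\[W^{-1}|\nabla W\cdot X^\phi|\le C\eps aQ|\nabla W|\le C\eps aW\sqrt{QE}\le C\eps(\cD+\cQ).\]
Test with $\eta^2W^\beta$, where $\eta$ is a cut-off function and $0<\beta\le p$. If $\eps$ is small, we obtain
\[\int\eta^2W^\beta\cD\,dx\le C\int(\eta^2+|\nabla\eta|^2)W^\beta d\nu.\]
Now apply Lemma \ref{lem:sob} to $\varphi=\eta W^{\beta/2}$, using $W^{-1}A\nabla W\cdot\nabla W+\sigma|\nabla W|^2\le C\cD$. For $r/4\le t<t'\le r/2$, this gives
\[\Big(\int_{B_t}W^{\beta\chi}d\nu\Big)^{1/\chi}\le\frac C{(t'-t)^2}\int_{B_{t'}}W^\beta d\nu.\]
Iterate until the exponent reaches $p$. Since $\sum_{j\ge0}\chi^{-j}=n$, we find
\begin{equation}\label{eq:rh}
\|W\|_{L^p(B_t,\nu)}\le\big(C(t'-t)^{-2n}\big)^{1/\beta}\|W\|_{L^\beta(B_{t'},\nu)},
\end{equation}
with $C$ independent of $\beta\in(0,p]$.

\emph{Step 2. An $L^p$ bound.} We use the argument of Bombieri and Giusti \cite{BG}. Let $\Xi(t)=\log^+\|W\|_{L^p(B_t,\nu)}$. Suppose that $\Xi=\Xi(t')$ is large, and take $\beta=(\log\Xi)/\Xi\le p/2$. By Corollary \ref{cor:LlogL}, the set $B_{t'}\cap\{\log W>\Xi/2\}$ has $\nu$-measure at most $C/\Xi$. Using H\"older's inequality on this set, we get
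\[\int_{B_{t'}}W^\beta d\nu\le Ce^{\beta\Xi/2}+(C/\Xi)^{1/2}e^{\beta\Xi}\le Ce^{\beta\Xi/2}.\]
So \eqref{eq:rh} gives
\[\Xi(t)\le\frac\Xi2+\frac\Xi{\log\Xi}\log\big(C(t'-t)^{-2n}\big).\]
Either the last term is at most $\Xi/4$, or $\Xi\le C(t'-t)^{-8n}$. Hence, in all cases,
\[\Xi(t)\le\tfrac34\Xi(t')+C(t'-t)^{-8n}.\]
As $\Xi(r/2)$ is finite, the usual absorption lemma yields $\Xi(r/4)\le C$. In particular, $\int_{B_{r/4}}W^{5n+1}dx\le C$.

\emph{Step 3. The $L^\infty$ bound.} We finish by an iteration of the kind used for non-standard growth \cite{Ma}. By \eqref{eq:YI} and \eqref{eq:Wk}, $\dv Y^I\ge\cD-CW^4$ and $\cD\ge cW^{-3}|\nabla W|^2$. Testing with $\eta^2W^\beta$, for any $\beta\ge1$, gives
\[\int\eta^2W^{\beta-3}|\nabla W|^2\le C\int(\eta^2+|\nabla\eta|^2)W^{\beta+4}.\]
By the Sobolev inequality,
\[\|\eta^2W^{\beta-1}\|_{L^\chi}\le C\beta\int(\eta^2+|\nabla\eta|^2)W^{\beta+4}.\]
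The exponents $p_j=5n+\chi^j$ satisfy $p_{j+1}=\chi(p_j-5)$. Let $I_j$ be the integral of $W^{p_j}$ over the ball of radius $(1+2^{-j})r/8$. Then $I_{j+1}\le(C^{j+1}I_j)^\chi$, and so $I_j^{\chi^{-j}}\le CI_0$. Since $p_j\chi^{-j}\to1$, we conclude that $\sup_{B_{r/8}}W\le CI_0$.
\end{proof}

\section{Jumps and the cut locus}\label{s:jumps}

\subsection{Almost no jump reaches the cut locus}

We use the fact that the distance fails to be semiconvex at cut points, as in \cite[Proposition 2.5]{CMS}.

\begin{lemma}\label{lem:cut}
If $u$ is a local minimizer, then $u^+\notin\Cut(u^-)$ at $\cH^{n-1}$-almost every point of $J_u$.
\end{lemma}

\begin{proof}
Let $\xi$ be a smooth vector field on $\cn$, with flow $\Phi_t$. On $J_u$, define
\[\Delta_t=t^{-2}\big[d_h(\Phi_tu^+,\Phi_tu^-)+d_h(\Phi_{-t}u^+,\Phi_{-t}u^-)-2d_h(u^+,u^-)\big].\]
Transporting a minimizing geodesic by the flow shows that $\Delta_t\le Cd_h(u^+,u^-)$ for small $t$.

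For $\eta\in C_c^\infty(\Omega)$, compare $u$ with the two maps $\Phi_{\pm t\eta(x)}(u(x))$. By the chain rule, the bulk and Cantor terms of $\cA$ have second differences $O(t^2)$. Minimality therefore gives $\int_{J_u}\eta^2\Delta_{t\eta}\,d\cH^{n-1}\ge-C$. By Fatou's lemma, the set of points where $\Delta_t\to-\infty$ as $t\to0$ is $\cH^{n-1}$-null.

Apply this to a countable family of vector fields with the following property: for any $p\ne p'$, the fields of the family that vanish near $p$ span $T_{p'}\cn$. It suffices to show that, if $u^+\in\Cut(u^-)$, then $\Delta_t\to-\infty$ for one of the fields vanishing near $u^-$.

Suppose first that two minimizing geodesics from $u^-$ reach $u^+$, with velocities $e\ne e'$. The first variation formula gives $\Delta_t\le C-|\ip{\xi(u^+)}{e-e'}|/|t|$. We choose $\xi$ so that this inner product is non-zero.

Otherwise, there is a minimizing geodesic $\gamma:[0,L]\to\cn$ with a Jacobi field $J$ such that $J(0)=0$, $J(L)=0$ and $J'(L)\ne0$. Choose $\xi$ with $\ip{\xi(u^+)}{J'(L)}\ne0$, and a field $Y$ along $\gamma$ from $0$ to $\xi(u^+)$. Vary $\gamma$ in the direction $Y+\alpha J$, with endpoint $\Phi_tu^+$. The second variation formula gives
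\[\limsup_{t\to0}\Delta_t\le C+2\alpha\ip{\xi(u^+)}{J'(L)}\]
for every $\alpha\in\R$, with $C$ independent of $\alpha$. Hence $\Delta_t\to-\infty$.
\end{proof}

\subsection{Proofs of the main results}

\begin{prop}\label{prop:nojump}
If $u$ is a local minimizer, the set of points of $J_u$ at which $u^-$ and $u^+$ are joined by a tame geodesic is $\cH^{n-1}$-null.
\end{prop}

\begin{proof}
At such a point $x_0$, Proposition \ref{prop:approx} applies to that geodesic. By Corollary \ref{cor:LlogL}, the gradients of the approximations are bounded in $L\log L$ near $x_0$, and hence they are equi-integrable. So $u\in W^{1,1}$ in a ball around $x_0$, and $J_u$ is null in this ball. Countably many such balls cover the set in question.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
(a) Let $x_0\notin S_u$. Apply Propositions \ref{prop:approx} and \ref{prop:lip} with $L=0$, where $\Sigma$ is the approximate limit of $u$ at $x_0$. They show that $u$ is Lipschitz near $x_0$, with values in $\cT_\eps$. Say $|du|\le M$ there.

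Choose $G_0$ as in Lemma \ref{lem:ell}, vanishing on $[0,M^2]$. Since $G_0\ge0$, the map $u$ also locally minimizes $\int G(|du|^2)$ near $x_0$. So it is smooth there. Thus $\Omega\setminus S_u$ is open, $u$ is smooth on it, and $D^cu=0$.

(b) Let $\gamma$ be a minimizing geodesic of length $L>0$ whose endpoints are not cut points of each other. If $\kappa L^2<\pi^2$, then $\gamma$ is tame. Indeed, take $y(s)=\cos(\alpha(s-L/2))$ with $\max\{\kappa,0\}<\alpha^2<\pi^2/L^2$. So the first assertion follows from Lemma \ref{lem:cut} and Proposition \ref{prop:nojump}. The bound on the measure then follows from \eqref{eq:A} and $\cH^{n-1}(S_u\setminus J_u)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\gamma:[0,L]\to\cn$ be minimizing, with $L>0$ and $\gamma(L)\notin\Cut(\gamma(0))$. We show that $\gamma$ is tame in each case.

If $\kappa(\diam\cn)^2\le\pi^2$, then $\kappa L^2<\pi^2$, because $L<\diam\cn$. This case includes $m=1$, where we may take $\kappa=0$.

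If $\cn$ is locally symmetric, the Jacobi operator is parallel along $\gamma$, and $K$ is its constant largest eigenvalue on $(\gamma')^\perp$. The absence of conjugate points gives $KL^2<\pi^2$. So a cosine serves as $y$ again.

If $m=2$, then $y''+Ky=0$ is the Jacobi equation itself. As there are no conjugate points, the first Dirichlet eigenvalue of $-d^2/ds^2-K$ on a slightly larger interval is positive. We take $y$ to be its positive eigenfunction.

Lemma \ref{lem:cut} and Proposition \ref{prop:nojump} now give $\cH^{n-1}(J_u)=0$, and hence $\cH^{n-1}(S_u)=0$. Together with Theorem \ref{thm1}(a), this shows that $Du$ has no singular part and that $u$ is smooth off the closed null set $S_u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
By compactness and lower semicontinuity, $\cA(\cdot;B)$ has a minimizer among the maps in $BV(B;\cn)$ that equal $u_0$ outside $\Omega$. Its restriction to $\Omega$ is a local minimizer, so it belongs to $W^{1,1}(\Omega;\cn)$ by Theorem \ref{thm2}. For maps in this space, extended by $u_0$, the value of $\cA(\cdot;B)$ differs from the functional in the statement by a constant.
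\end{proof}

\end{document}
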